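\documentclass{article}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\sF}{\mathsf F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\J}{\mathbb J}
\newcommand{\sz}{\mathsf z}
\newcommand{\df}[1]{[\![#1]\!]}
\newcommand{\proof}{\noindent{\em Proof\quad}}
\newcommand{\myqed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\title{Radiation reaction and the Lorentz force law for solitons in the nonlinear Klein--Gordon--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

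\begin{abstract}
We study charged solitons of the nonlinear Klein--Gordon--Maxwell system, with small coupling constant $e$, in an external field which exerts a force of order $\ve$ and varies over distances of order $1/\delta$. Long and Stuart derived the Lorentz force law for $\ve=e$ and $e\ll\delta\ll e^{1/2}$, up to a small multiple of the time $1/e$. They proposed that a higher order computation should give the Landau--Lifshitz equation. We first prove stability and the Lorentz force law up to time $T/\ve$, for every $T$, with no relation between the three small parameters. For $\ve=e$ and $\delta\le e^c$, with any $c>0$, the error in energy norm is $O(e)$, and this is sharp. We then derive the radiation reaction. For $e$ fixed and $\delta=\ve\to0$, every solution starting within $o(\ve^{1/2})$ of a stable soliton follows a solution of the Landau--Lifshitz equation, with an error smaller than the radiation reaction term. If the field is switched on smoothly, we determine the motion to all orders in $\ve$, uniformly in $e$.
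\end{abstract}

\tableofcontents

\section{Statement of results}

\subsection{Introduction}

This article concerns the motion of a charged soliton under the combined action of an external field and of the field which it radiates. We describe the results informally first. The definitions follow in \S\ref{ext} and \S\ref{sol}, and the theorems in \S\ref{main}.

\subsubsection{The equations}

On Minkowski space, with signature $(+,-,-,-)$, we consider
\begin{equation}\label{kgm}
\partial^\mu F_{\mu\nu}=eJ_\nu,\qquad D_\mu D^\mu\phi+\V'(\phi)=0,
\end{equation}
where
\[
D_\mu=\partial_\mu-ia_\mu-ieA_\mu,\qquad F=dA,\qquad J_\mu=\langle i\phi,D_\mu\phi\rangle,
\]
and $\langle z,z'\rangle=\Re(z\bar z')$. Here $\phi$ is a complex scalar field, $A$ is the potential which it generates, and $a$ is $e$ times a given external potential. This is the system of Long and Stuart \cite{LS} with the background subtracted. We keep their hypotheses on the potential:
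\begin{itemize}
\item[(H)] $\V:\mathbb C\to\R$ is smooth and depends only on $|\phi|$. Near zero $\V=\frac12m^2|\phi|^2+O(|\phi|^4)$ with $m>0$, and $|\V'''(\phi)|\le C(1+|\phi|^{s-3})$ for some $s\in(3,6)$.
\end{itemize}

\subsubsection{Informal statement of results}

There are three small parameters: the coupling constant $e$, the size $\ve$ of $\F=da$, and the inverse $\delta$ of the length over which $\F$ varies.
\begin{quote}
{\em A solution which starts near a stable soliton stays near one, and obeys the Lorentz force law, for times $T/\ve$ with $T$ arbitrary. If $\delta=\ve\to0$ with $e$ fixed, the first correction to this law is the Landau--Lifshitz radiation reaction. The mass which enters is the total rest energy of the soliton, including that of its Coulomb field.}
\end{quote}

\subsubsection{Motivation and related work}

One way to give meaning to the self-force on a charge is to replace the charge by a solution of a well-posed field theory, and to derive its equation of motion as an asymptotic law. Kunze and Spohn \cite{KS} did this, radiation reaction included, for the Abraham model; see also \cite{Sp}. In that model the charge is rigid and Lorentz invariance is lost. Gralla, Harte and Wald \cite{GHW} treat general matter, but assume that a family of solutions with the required scaling behaviour exists.

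For \eqref{kgm}, the solitons were constructed and shown to be stable by Long \cite{Lo}. Long and Stuart \cite{LS} proved the Lorentz force law when $\ve=e$ and $e\ll\delta\ll e^{1/2}$, for data within $o(e^{1/2})$ of a soliton and times up to $T_0/e$ with $T_0$ small. They left open both the optimal scaling and the derivation of the Landau--Lifshitz equation.

The closest later result known to us is that of Miao, Yang and Yu \cite{MYY}. They reach times $T/\ve$, for any $T$, in a constant magnetic field of size $\ve^2$ with $e\le c\ve$. The initial velocity must be parallel to the field, so that the motion is uniform to leading order. They treat pure power potentials, which are not smooth, and control higher norms; in these two respects their theorem is not covered by ours. We know of no earlier derivation of radiation reaction for solutions of \eqref{kgm}.

Our stability estimate combines the modulation method \cite{We,St,FGJS} with a relative energy in the sense of Dafermos \cite{Da}. Constructing an approximate solution to high order and then correcting it is a familiar strategy, used for small black holes by Hintz \cite{Hi}. The use of Huygens' principle to expand the self-field follows \cite{KS}, and the splitting of that field into symmetric and radiative parts is Dirac's \cite{Di}.

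\subsubsection{Notation}

The indices $k,l$ are spatial, $\mu,\nu$ are space-time indices, and $\alpha\in\{0,1,2,3\}$ labels the phase rotation and the three translations. Repeated indices are summed. For a velocity $u=(u^k)$ we put $u^0=1$, $u_k=-u^k$ and $\gamma=(1-|u|^2)^{-1/2}$. We write $\langle y\rangle=(1+|y|^2)^{1/2}$, $\mathcal S$ for the Schwartz class, and $\mathbb P$ for the projection onto divergence free fields. The macroscopic variables are $(\tau,\mathsf x)=(\ve t,\ve x)$.

\subsection{The external field and the Cauchy problem}\label{ext}

Let $0<e,\ve,\delta\le1$. We assume:
\begin{itemize}
\item[(BG)] $a$ is smooth, in Coulomb gauge, and bounded with all its derivatives. Its field satisfies $|\nabla_{t,x}^n\F|\le L_n\ve\delta^n$ for all $n\ge0$.
\end{itemize}
The scaling of \cite{LS} is the case $\ve=e$. No constant below depends on the bounds for $a$ itself. We may therefore cut off an unbounded potential at an arbitrarily large distance, so constant fields are allowed on any prescribed bounded region of space-time.

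We put $A$ in Coulomb gauge. A state is then $\Psi=(\phi,\psi,A,E)$, where $\psi=D_0\phi$, the fields $A=(A_k)$ and $E=\partial_tA$ are divergence free, and $A_0=e(-\triangle)^{-1}J_0$. Let $I\Psi=(i\phi,i\psi,0,0)$ and $\cD_\mu=\partial_\mu-a_\mu I$. The equations become
\begin{equation}\label{ham}
\cD_0\Psi=X(\Psi):=\bigl(\psi+ieA_0\phi,\ D_kD_k\phi-\V'(\phi)+ieA_0\psi,\ E,\ \triangle A+e\mathbb P(J_k)\bigr).
\end{equation}
The energy space $\cH=H^1\times L^2\times\dot H^1\times L^2$ is given the covariant norm
\[
\|\Psi\|^2=\int|\phi|^2+\sum_k|\cD_k\phi|^2+|\psi|^2+|\nabla A|^2+|E|^2 .
\]
We use the following result, which builds on \cite{KM}.

\begin{proposition}[{\cite[Proposition 1]{LS}}]\label{lwp}
Under (H) and (BG), data in $\cH$ give a unique solution of \eqref{ham}, continuous in $\cH$, for a time which depends on the data only through their norm. The solution depends continuously on the data, and higher Sobolev regularity persists.
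\end{proposition}

Identities whose integrated form is continuous on $\cH$ may thus be checked for regular solutions.

\subsection{Non-topological solitons}\label{sol}

\subsubsection{Hamiltonian formalism}

The energy and momentum densities are
\[
T^{00}=\tfrac12\bigl(|\psi|^2+{\textstyle\sum_k}|D_k\phi|^2+|E-\nabla A_0|^2+|\mathrm{curl}\,A|^2\bigr)+\V(\phi),\qquad
T^{0k}=-\langle\psi,D_k\phi\rangle-F_{0l}F_{kl}.
\]
Put $H=\int T^{00}$, $P^k=\int T^{0k}$ and $Q=\int J_0$. Solutions satisfy
\begin{equation}\label{laws}
\partial_\mu J^\mu=0,\qquad \partial_\mu T^{0\mu}=\F^0{}_\mu J^\mu,\qquad \frac{dP^k}{dt}=\int\F^k{}_\mu J^\mu .
\end{equation}
By the Gauss law, $\Pi_k:=-P^k=\int\langle\psi,\cD_k\phi\rangle+E\cdot\partial_kA$. Write $(G_\alpha)=(Q,\Pi_k)$ and $(Z_\alpha)=(I,\cD_k)$, and let $\J(v_1,v_2,v_3,v_4)=(v_2,-v_1,v_4,-v_3)$. Then $X=\J H'$ and $Z_\alpha=\J G_\alpha'$.

The $G_\alpha$ are bounded quadratic forms on $\cH$. The diamagnetic and Sobolev inequalities bound $\phi$ in $L^2\cap L^6$, $A$ in $L^6$ and $J_0$ in $L^{6/5}$. Hence on bounded sets $H''$ is Lipschitz, uniformly in $a$, and $H$ differs from its $e=0$ version by $O(e)$ in $C^2$.

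When $a=0$, a soliton with velocity $u$ and phase frequency $\Omega$ is a critical point of
\[
\Lambda=H+u^k\Pi_k-\Omega Q .
\]

\subsubsection{The $e=0$ case}

We assume the hypotheses (SOL), (KER) and (POS) of \cite{LS}, and fix a frequency $\omega_0\in(-m,m)$ satisfying the stability condition $\partial_\omega(\omega\|f_\omega\|_{L^2}^2)<0$ of \cite{GSS}. The first two hypotheses provide, for $\omega$ near $\omega_0$, a positive radial solution $f_\omega\in\mathcal S$ of $-\triangle f+\V'(f)=\omega^2f$, smooth in $\omega$.

We label solitons by $p=(Q,u)$, where $Q=\omega\|f_\omega\|^2_{L^2}$, and let $Q_0$ correspond to $\omega_0$. The neutral soliton is $S^0_p=(w^0_p,0,0)$, with $w_p^0=(\varphi^0_p,\varpi^0_p)$ and
\[
\varphi_p^0(y)=\exp(-i\gamma\omega u\cdot y)f_\omega(\gamma y_\parallel+y_\perp),\qquad
\varpi^0_p=(i\Omega^0_p-u\cdot\nabla)\varphi^0_p,\qquad \Omega_p^0=\omega/\gamma .
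\]
Its current is $J^\mu=J^0u^\mu$, with $J^0$ even and of one sign. Its momentum is $M_0\gamma u$, where $M_0=\frac13\|\nabla f_\omega\|_{L^2}^2+\omega^2\|f_\omega\|_{L^2}^2$.

Let $\cL$ be the Hessian of $\Lambda$ at $w^0_p$. Let $\mathfrak t_p$ be the span of the eight vectors $Z_\alpha w^0_p$ and $\partial_pw_p^0$. The third hypothesis, for which \cite{St} gives sufficient conditions, reads:
\begin{itemize}
\item[(POS)] $\cL$ is coercive in $H^1\times L^2$ on the symplectic complement $\mathfrak n_p$ of $\mathfrak t_p$, locally uniformly in $p$.
\end{itemize}
Position and phase will be fixed using $\chi_\alpha=Z_\alpha\varphi^0_p$, taken with $a=0$, and $\ell_\alpha(\varphi,\varpi)=\int\langle\varphi,\chi_\alpha\rangle$.

\subsubsection{The general case}

Let $K$ be the set of $p$ with $Q$ in a small closed interval about $Q_0$ and $|u|\le u_1$, where $u_1<1$.

\begin{lemma}\label{charged}
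There is $e_0(K)>0$ such that for $e\le e_0$ and $p\in K$ there is a soliton $S_p=(w_p,A_p,E_p)$ with charge $Q$, velocity $u$ and frequency $\Omega_p$. The pair $(w_p,\Omega_p)\in\mathcal S\times\R$ is smooth in $(p,e)$, even in $e$, and equal to $(w^0_p,\Omega_p^0)$ at $e=0$. The pair $(A_p,E_p)$ and its derivatives in $y$ and $p$ are $O(e)$ in $\dot H^1\times L^2$, and the electromagnetic field is $O(e\langle y\rangle^{-2})$. Moreover
\[
H(S_p)=M\gamma,\qquad P(S_p)=M\gamma u,\qquad \int J^k(S_p)=Qu^k,
\]
where $M=M_0+O(e^2)$ depends only on $Q$ and $e$.
\end{lemma}

This version of the existence theorem of \cite{Lo} is proved in appendix \ref{appsol}.

To place a profile $W=(w,A,E)$ at the point $\xi$ in the external field, we use parallel transport along rays:
\[
(\cT_{\xi,\theta}W)(\xi+y)=\bigl(\exp(i\theta+i\vartheta(y))\,w(y),A(y),E(y)\bigr),\qquad
\vartheta(y)=\int_0^1y^ka_k(t,\xi+sy)\,ds .
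\]

\subsection{The main theorems}\label{main}

Fix $T>0$, an integer $N\ge2$, and $p_0=(Q_0,u_0)$ with $|u_0|<1$. Constants and smallness conditions depend only on these, on $\V$ and on the $L_n$. We consider any solution of \eqref{ham} with
\begin{equation}\label{data}
\|\Psi(0)-\cT_{0,0}S_{p_0}\|\le\eta .
\end{equation}
In the statements $Q$ is its conserved charge and $M$ is the corresponding mass from lemma \ref{charged}.

\subsubsection{Stability and the Lorentz force}

\begin{theorem}\label{stab}
If $\varrho=\eta+e+\ve+\delta^N$ is sufficiently small, the solution exists on $[0,T/\ve]$. There are $C^1$ functions $\xi,\theta,u$ on this interval, with $|u|\le u_1<1$, such that
\[
\|\Psi(t)-\cT_{\xi(t),\theta(t)}S_{(Q,u(t))}\|\le C\varrho .
\]
\end{theorem}

\begin{theorem}\label{lorentz}
The functions in theorem \ref{stab} can be chosen so that
\[
\dot\xi=u+O(\varrho^2+\ve\delta),\qquad
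\frac d{dt}(M\gamma u^k)=Q\F^k{}_\mu(t,\xi)u^\mu+O\bigl(\ve(\varrho+\delta^2)\bigr).
\]
\end{theorem}

\begin{remark}{\rm
In the regime and gauge of \cite{LS}, our norm is equivalent to theirs and the factor $\exp(i\vartheta)$ changes the soliton by $O(e)$. For $\eta=o(e^{1/2})$ we recover their $o(e)$ bounds, now for every $T$. If $\ve=e$ and $\delta\le e^c$ for some $c>0$, taking $N\ge1/c$ gives $\varrho\le\eta+3e$. The resulting bound $O(e)$ for soliton data is sharp; see remark \ref{sharp}.}
\end{remark}

\subsubsection{Radiation reaction}

Now let $\delta=\ve$ and $\F(t,x)=\ve\sF(\ve t,\ve x)$. Consider a macroscopic world line $\tau\mapsto(\tau,q(\tau))$ with four-velocity $U$, and let a prime denote differentiation in proper time. With $(\sF U)^\mu=\sF^\mu{}_\nu U^\nu$, the Landau--Lifshitz equation \cite[\S76]{LL} for a particle of mass $M$ and electric charge $eQ$ is
\begin{equation}\label{LL}
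MU'=Q\sF U+\ve\,\frac{e^2Q^2}{6\pi}\Bigl[\frac QM(U^\mu\partial_\mu\sF)U+\frac{Q^2}{M^2}\bigl(\sF\sF U+(\sF U\cdot\sF U)U\bigr)\Bigr].
\end{equation}

\begin{theorem}\label{rr}
There is $e_0>0$ such that the following holds for $e\le e_0$, when $\ve$ and $\eta$ are small independently of $e$. The solution exists on $[0,T/\ve]$. There are a solution $q$ of \eqref{LL}, with $q(0)=0$ and $|\dot q(0)-u_0|\le C(\eta+\ve)$, and $C^1$ functions $\xi,\theta$, such that
\begin{gather}
\|\Psi(t)-\cT_{\xi(t),\theta(t)}S_{(Q,\dot q(\ve t))}\|\le C(\eta+\ve+e\ve^{1/2}),\label{close}\\
|\ve\xi(t)-q(\ve t)|\le C(\eta+\ve)(\eta+\ve^{1/2}).\label{track}
\end{gather}
For the two scalar components the bound in \eqref{close} is $C(\eta+\ve)$.
\end{theorem}

The radiation reaction term in \eqref{LL} has order $e^2\ve$. For $e$ fixed and $\eta=o(\ve^{1/2})$ the error in \eqref{track} is $o(\ve)$, so the theorem resolves this term. When $e$ tends to zero with $\ve$, higher order terms are needed.

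\begin{theorem}\label{all}
There are forces $\mathsf f_0,\mathsf f_1,\dots$, each a smooth function of $\dot q$, $Q$, $e$ and finitely many derivatives of $\sF$ at $(\tau,q)$, with the following properties.

(i) Each $\mathsf f_n$ is even in $e$, and $\mathsf f_n|_{e=0}=0$ for odd $n$.

(ii) For $N=2$ the equation
\begin{equation}\label{odeN}
\frac d{d\tau}(M\gamma\dot q)=\sum_{n<N}\ve^n\mathsf f_n
\end{equation}
is the Landau--Lifshitz equation \eqref{LL}.

(iii) Suppose that $\sF=0$ for $\tau\le0$, and let $q$ solve \eqref{odeN} with $q(0)=0$, $\dot q(0)=u_0$. Let $e\le e_0$, where $e_0$ does not depend on $N$, and let $\ve,\eta$ be small. Then there are $\xi,\theta$ on $[0,T/\ve]$ for which \eqref{close} holds and
\[
\|\Psi(t)-\cT_{\xi,\theta}W(t)\|+|\ve\xi(t)-q(\ve t)|+|\dot\xi(t)-\dot q(\ve t)|\le C(\eta+\ve^N),
\]
where $W$ is the deformed soliton constructed in \S\ref{approx}.
\end{theorem}

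\begin{remark}{\rm
Write $\mathsf f_1=e^2\mathsf f_{LL}$. In the scaling $\ve=e$ of \cite{LS}, and for $N\ge4$, the right side of \eqref{odeN} is
\[
\mathsf f_0+e^2\,\mathsf f_2|_{e=0}+e^3\,\mathsf f_{LL}+O(e^4).
\]
The term of order $e^3$ is thus exactly the Landau--Lifshitz force. It is preceded by two effects of order $e^2$: the renormalization $M-M_0$ of the mass, and the finite size force $\mathsf f_2|_{e=0}$, which is present without any back reaction.

We do not evaluate $\mathsf f_2$ in closed form. Nor do we reach the longer times, of order $(e\ve)^{-2}$, over which radiation changes the motion at leading order.}
\end{remark}

\section{Stability: proof of theorem \ref{stab}}

The Lorentz force is bounded by a constant times $L_0|Q|\ve$, uniformly for $|u|<1$. We fix $u_1$, and so $K$, such that on $|u|=u_1$ the momentum exceeds by a definite amount any that this force can produce from $p_0$ in time $T/\ve$.

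\subsection{Ansatz for the solution}

Write $\cT=\cT_{\xi(t),\theta(t)}$ and $\dot\xi^0=1$, and define
\[
b_k(y)=\int_0^1s\,y^l\F_{lk}(t,\xi+sy)\,ds,\qquad b_0(y)=\int_0^1y^l\F_{l\mu}(t,\xi+sy)\dot\xi^\mu\,ds .
\]
These functions are $O(\ve\langle y\rangle)$ with all $y$ derivatives, and each derivative in $(t,\xi)$ gains a factor $\delta$. Differentiating $\vartheta$ gives
\begin{equation}\label{frame}
\cD_k\cT W=\cT(\partial_k-b_kI)W,\qquad
\dot\xi^\mu\cD_\mu\cT W=\cT\bigl(\partial_t+(\theta^\flat-b_0)I\bigr)W,
\end{equation}
where $\theta^\flat=\dot\theta-a_\mu(t,\xi)\dot\xi^\mu$. A subscript $b$ on a functional of profiles means that $(b_k)$ replaces $(a_k)$. Without a subscript, functionals of profiles are taken with no external field.

A {\em reference family} consists of a profile $W(t,\xi,p)$ with scalar components in $\mathcal S$, a frequency $\Omega(t,p)$, and a differential equation for $p(t)$ whose right side depends on $(t,\xi,p)$. All of these are $C^1$. Given curves $\xi,\theta$, we put
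\[
\Psi=\Phi+v,\qquad\Phi=\cT W,\qquad\sigma=(\theta^\flat-\Omega,\ u-\dot\xi),\qquad\nabla_t=\cD_0+u^k\cD_k-\Omega I .
\]
A solution satisfies $\nabla_t\Psi=\J\Lambda'(\Psi)$. By \eqref{frame},
\begin{equation}\label{ref}
\nabla_t\Phi=Y+R+\sigma^\alpha Z_\alpha\Phi,\qquad Y=\J\Lambda'(\Phi),\qquad
R=\cT\bigl(\partial_tW-b_0IW-\J\Lambda_b'(W)\bigr).
\end{equation}
Here $\partial_tW$ is the total derivative along the curves. The residual $R$ is affine in $\sigma$.

\subsection{The main growth estimate}

\begin{proposition}\label{growth}
There is $c_0=c_0(K)>0$ with the following property. Suppose that $e\le c_0$ and that, for $p\in K$, a reference family satisfies
\begin{enumerate}
\item[(R1)] $\|\Phi-\cT S_p^0\|+|\Omega-\Omega^0_p|\le c_0$ and $\|Z_\alpha\Phi\|\le C_1$;
\item[(R2)] $|\dot p|+|\dot\Omega|+\|Y\|\le C_1\ve$;
\item[(R3)] $\|R|_{\sigma=0}\|\le r(t,\xi)\le C_1\ve$ and $\|\partial R/\partial\sigma\|\le C_1\ve$.
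\end{enumerate}
Then there are $c_1,C>0$, depending on $K$ and $C_1$, such that for $\ve\le c_1$ one can choose $\xi,\theta$, vanishing at $t=0$, with
\[
|\sigma|\le C(\|v\|+r),\qquad \|v(t)\|\le C\exp(C\ve t)\Bigl(\|v(0)\|+\int_0^tr\Bigr).
\]
The solution and the curves exist, and these bounds hold, for as long as $\|v\|\le c_1$ and $p\in K$.
\end{proposition}

The proof is in \S\ref{pfgrowth}.

\subsection{Completion of the proof of theorem \ref{stab}}

The uncorrected soliton has a residual of order $\ve$, which is too large, so we deform it. At $e=0$ and $\dot\xi=u$, the part of $\J\Lambda_b'(S^0_p)+b_0IS_p^0$ which is linear in the external field has scalar components
\[
g(t,\xi,p)=i(b_0-u^kb_k)w^0_p-\bigl(0,\ 2ib_k\partial_k\varphi_p^0+i(\partial_kb_k)\varphi^0_p\bigr).
\]
In $\mathcal S$ we have $\nabla_{t,\xi}^ng=O(\ve\delta^n)$, and likewise for the derivatives in $p$. Let $\mathfrak d=\partial_t+u\cdot\partial_\xi$. By lemma \ref{linear}(ii) we can solve successively
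\[
\J\cL\tilde w_n-\lambda_n\cdot\partial_pw_p^0=h_n,\qquad\ell(\tilde w_n)=0,\qquad h_0=-g,\quad h_n=\mathfrak d\tilde w_{n-1}.
\]
The solution operator does not depend on $(t,\xi)$, so $(\tilde w_n,\lambda_n)=O(\ve\delta^n)$. Put $\tilde w=\sum_{n<N}\tilde w_n$ and take the reference family
\[
W=S_p+(\tilde w,0,0),\qquad\Omega=\Omega_p,\qquad\dot p=\sum_{n<N}\lambda_n,\qquad p(0)=p_0 .
\]
Since $\Lambda'(S_p)=0$ and $S_p=S^0_p+O(e)$, we have $Y=O(\ve)$ and
\[
R=\cT\bigl(\dot p\cdot\partial_pw^0_p+\mathfrak d\tilde w-\J\cL\tilde w-g,\ 0,\ 0\bigr)+O\bigl(\ve(e+\ve+|\sigma|)\bigr).
\]
The displayed scalar part telescopes to $\mathfrak d\tilde w_{N-1}=O(\ve\delta^N)$. So (R1)--(R3) hold with $r=C\ve(e+\ve+\delta^N)$. As $\|v(0)\|\le\eta+C\ve$, proposition \ref{growth} gives $\|v\|\le C\varrho$ while $t\le T/\ve$ and $p\in K$.

On that interval $G_\alpha(S_p)=G_\alpha(\Psi)+O(\varrho)$. Now $Q(\Psi)$ is constant. Also $J(\Psi)$ is within $O(\varrho)$ of the current of $S^0_p$ in $L^1$, so \eqref{laws} bounds $dP/dt$ by the Lorentz force plus $O(\ve\varrho)$. By the choice of $K$, the parameter $p$ cannot reach its boundary before time $T/\ve$.

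Finally we redefine $u$ by $M\gamma u=P(\Psi)$, and replace $p$ by $(Q(\Psi),u)$. This changes $p$ by $O(\varrho)$ and proves the theorem. \myqed

\section{The Lorentz force law: proof of theorem \ref{lorentz}}

Keep the last choice of $p$. We have $\Psi=\cT S_p^0+O(\varrho)$, and the current of $S^0_p$ is even. The last identity in \eqref{laws} therefore gives the equation for $M\gamma u$. It remains to choose the centre.

We first compute the energy. By \eqref{frame},
\[
\Lambda(\cT S_p)=\Lambda(S_p)-\int b_k(J_k+u^kJ_0)(S_p)+O(\ve^2).
\]
The integral is $O(e^2\ve)$, because $J_k+u^kJ_0$ vanishes for the neutral soliton. Also $\Lambda'(\cT S_p)=O(\ve)$ in $\cH^*$. Hence $\Lambda(\Psi)=\Lambda(S_p)+O(\varrho^2)$. The states $\Psi$ and $S_p$ have the same charge and momentum, so
\[
H(\Psi)=M\gamma+O(\varrho^2),\qquad P/H=u+O(\varrho^2).
\]

Let $h(y)=y\,\varsigma(\varrho y)$, where $\varsigma$ is a radial cut-off equal to $1$ on the unit ball, and put $d=\int h(x-\xi)T^{00}\,dx$. Expand about $\cT S^0_p$. The term of order zero is $O(\ve)$ by parity, the linear terms are $O(\varrho)$, and the remaining terms are $O(\varrho^{-1}\varrho^2)$. Thus $d=O(\varrho)$. The same expansion gives
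\[
\int h\F^0{}_\mu J^\mu=O(\ve\delta+\ve\varrho),\qquad\int_{|x-\xi|\ge1/\varrho}|T^{0\mu}|=O(\varrho^2).
\]
Since $\nabla h$ is bounded, and is the identity for $|y|\le1/\varrho$, \eqref{laws} yields $\dot d=P-H\dot\xi+O(\varrho^2+\ve\delta)$. As $\dot H=O(\ve)$, the corrected centre $\xi+d/H$ has derivative $u+O(\varrho^2+\ve\delta)$.

We move the centre by $d/H=O(\varrho)$ and transport the phase along this segment. This changes $\cT S_p$ by $O(\varrho)$ and the force by $O(\ve\varrho)$, which proves the theorem. \myqed

\section{Modulation theory to all orders}\label{modth}

From now on $\F=\ve\sF(\ve\,\cdot)$, and $e$ need not tend to zero. We solve the Maxwell equations exactly, by the retarded potential, and expand only the scalar field and its current. The expansion of the retarded potential has coefficients which grow polynomially in $y$. They always multiply Schwartz functions, so no matching with a far zone is required.

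\subsection{Formal solutions}

Let $q(\tau)$ be any smooth curve with $p=(Q,u)\in K$, where $u=\dot q$. Evaluate $b$ at $\xi=q/\ve$, $\dot\xi=u$. It then depends on $\ve$ and $y$ only through $\ve y$, and vanishes at $\ve y=0$.

Let $\mathcal K_s$ be the kernel of $\mathbb P\,|\nabla|^{-1}\sin(s|\nabla|)$. In the moving frame, the retarded potential of a current $j(\tau,y)$ is
\begin{equation}\label{ret}
\cG_\ve j(\tau,y)=\int_0^\infty\bigl(\mathcal K_s*j(\tau-\ve s)\bigr)\Bigl(y+\frac{q(\tau)-q(\tau-\ve s)}\ve\Bigr)\,ds .
\end{equation}
By lemma \ref{retarded} it has an expansion $\sum\ve^n\cG_nj$. Each coefficient depends on finitely many derivatives of $u$ and $j$ at time $\tau$, and
\[
\cG_0=\mathbb P\bigl((u\cdot\nabla)^2-\triangle\bigr)^{-1}.
\]

Let $X^{sc}$ denote the first two components of $X$, and $J_b(w,A)$ the spatial current $(J_k)$. We solve the following system for $(w,j,\Omega,\lambda)$, where $\lambda\in\R^4$:
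\begin{equation}\label{sys}
\begin{gathered}
\ve\partial_\tau w=X_b^{sc}(w,A)+u^k(\partial_k-ib_k)w-i(\Omega-b_0)w+\lambda\cdot\partial_pw^0_p,\\
j=J_b(w,A),\qquad A=e\cG_\ve j,\qquad\ell(w)=0,\qquad Q(w)=Q .
\end{gathered}
\end{equation}
When $\lambda=0$, the first line says that the scalar part of the residual $R$ vanishes.

At $\ve=0$ the system is solved by the soliton $S_{p(\tau)}$, with $\lambda=0$. Its linearization there is invertible on Schwartz functions, smoothly in $(p,e)$, by appendix \ref{appsol}. Hence \eqref{sys} has a unique solution in formal power series in $\ve$ with this leading term. Each coefficient lies in $\mathcal S$ and is a smooth function of $Q$, $e$, and finitely many derivatives of $u$ at $\tau$ and of $\sF$ at $(\tau,q)$. It is even in $e$, since only $e^2$ occurs in the system.

\subsection{The modulation equation}

Let $w=(\varphi,\varpi)$, $g_0=Q(w)$ and $g_k=\int\langle\varpi,(\partial_k-ib_k)\varphi\rangle$. Pairing the first line of \eqref{sys} with $g_\alpha'(w)$ gives the balance of charge and momentum:
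\[
g_0'(w)(\lambda\cdot\partial_pw_p^0)=0,\qquad g_k'(w)(\lambda\cdot\partial_pw_p^0)=\ve\cB_k,
\]
where
\begin{equation}\label{B}
\cB_k=\frac{dg_k}{d\tau}-\int\sF_{k\mu}(\tau,q+\ve y)J^\mu\,dy+\frac{e^2}\ve\int j\cdot\partial_k\cG_\ve j\,dy .
\end{equation}
The Coulomb self-force does not appear, because $\int J_0\,\partial_k(-\triangle)^{-1}J_0=0$. In the same way,
\begin{equation}\label{skew}
\int j\cdot\partial_k\cG_0j=0\quad\text{for every }j,
\end{equation}
so $\cB$ is a power series in $\ve$. The matrix $g_\alpha'(w)\partial_pw^0_p$ equals $\partial_pG_\alpha(S_p^0)+O(e^2+\ve)$ and is invertible. Thus $\lambda$ vanishes to the same order as $\ve\cB$, and $\cB=0$ is the equation of motion.

\subsection{Computation of the first two terms}

Let $\sF^{rad}$ be half the difference of the retarded and advanced fields of a point charge $Q$ on the world line $q$. By Dirac's formula \cite{Di} (see also \cite{Sp}), this field is smooth near the world line, and on it
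\begin{equation}\label{dirac}
\sF^{rad}U=\frac Q{6\pi}\bigl(U''+(U'\cdot U')U\bigr).
\end{equation}

\begin{lemma}\label{two}
We have
\[
\cB_k=\frac d{d\tau}(M\gamma u_k)-Q\bigl(\sF+\ve e^2\sF^{rad}\bigr)_{k\mu}(\tau,q)\,u^\mu+O(\ve^2).
\]
If $e=0$, then $\cB$ is even in $\ve$.
\end{lemma}

\proof
{\em Order zero.} By \eqref{skew}, the last term of \eqref{B} begins with $e^2\int j_p\cdot\partial_k\cG_1j_p$, where $j_p$ is the current of $S_{p(\tau)}$. Let $(A,E)$ be the exact retarded field of this current, as in lemma \ref{retarded}. It satisfies
\[
\ve\frac d{d\tau}\int E\cdot\partial_kA=e^2\int j_p\cdot\partial_k\cG_\ve j_p .
\]
Divide by $\ve$, integrate in $\tau$ and let $\ve\to0$. Both parts of lemma \ref{retarded} together give
\[
e^2\int j_p\cdot\partial_k\cG_1j_p=\frac d{d\tau}\int E_p\cdot\partial_kA_p .
\]
Adding $dg_k/d\tau$ we obtain the derivative of $\Pi_k(S_p)=M\gamma u_k$. The middle term of \eqref{B} begins with $-Q\sF_{k\mu}u^\mu$, by lemma \ref{charged}.

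{\em The symmetric part.} Extend $q$ and $j$ smoothly to all $\tau$, with $\sup|\dot q|<1$ and $j$ of compact support in $\tau$. This does not affect the Taylor coefficients. Split $\cG=\cG^s+\cG^r$ by replacing $\int_0^\infty ds$ in \eqref{ret} with $\frac12\int_\R\mathrm{sgn}(s)\,ds$ and $\frac12\int_\R ds$ respectively. We shall see that $\cG^r=O(\ve)$. So \eqref{sys}, with $\cG^s$ in place of $\cG$, also has a unique formal solution $(w^s,j^s,\Omega^s,\lambda^s)$. Let $\cB^s$ be the corresponding series \eqref{B}.

Define the reflection
\[
\mathcal P(\varphi,\varpi,j)(y)=(\bar\varphi,-\bar\varpi,j)(-y).
\]
It fixes $w^0_p$ and changes the sign of $\ell$. The kernel $\mathcal K_s(x)$ is odd in $s$ and even in $x$. Consequently the symmetric system is invariant under
\[
(\ve,w,j,\Omega,\lambda)\mapsto(-\ve,\mathcal Pw,\mathcal Pj,\Omega,-\lambda).
\]
By uniqueness its solution is invariant too. Each of the three terms of $\cB^s$ is then even in $\ve$. This proves the last assertion, since $\cB=\cB^s$ when $e=0$.

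{\em The radiative part.} For $h\in C_c^\infty(\R;\R^3)$ put
\[
\mathsf A[h](\tau,\mathsf x)=\frac12\int_\R\mathcal K_{\tau-\tau'}(\mathsf x-q(\tau'))h(\tau')\,d\tau' .
\]
Since $|\dot q|<1$, repeated integration by parts in $\tau'$ shows that the spatial Fourier transform decreases rapidly. Hence $\mathsf A[h]$ is smooth. The scaling $\mathcal K_s(x)=\ve^2\mathcal K_{\ve s}(\ve x)$ gives
\[
\cG^r_\ve j(\tau,y)=\ve\int\mathsf A[j(\cdot,y')]\bigl(\tau,q+\ve(y-y')\bigr)\,dy' .
\]
Now $\int j_k=Qu_k+O(\ve)$, so
\begin{equation}\label{rad}
\cG_\ve^rj=\ve\,\mathsf A(\tau,q+\ve y)+\ve^2\,(\text{a function of }\tau\text{ alone})+O(\ve^3),
\end{equation}
where $\mathsf A=\mathsf A[(Qu_k)]$. The kernel $\mathcal K_s(x)$ vanishes for $|x|<|s|$, so near the world line the cut-off in $\tau$ has no effect on $\mathsf A$. There $(0,\mathsf A_k)$ is the Coulomb gauge potential of $\sF^{rad}$.

{\em Comparison.} Put $\beta(\tau)=e^2\mathsf A(\tau,q(\tau))$. By \eqref{rad}, the radiative part changes $eA$ by the constant vector $\ve\beta$, modulo $\ve^2$. We claim that
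\[
(w,j,\Omega,\lambda)=\bigl(\exp(i\ve\beta_ky^k)w^s,\ j^s,\ \Omega^s+\ve u^k\beta_k,\ \lambda^s\bigr)\quad\text{modulo }\ve^2 .
\]
The right side solves the differential equations in \eqref{sys} to this order, by gauge covariance and because $\lambda^s=O(\ve)$. It satisfies $\ell=0$ to this order because $iy^kw_p$ is fixed by $\mathcal P$. The claim follows by uniqueness.

In \eqref{B}, therefore, $g_k$ changes by $\ve Q\beta_k$ and $J^\mu$ is unchanged, modulo $\ve^2$. By \eqref{skew}, the contribution of $\cG^s$ to \eqref{B} is also unchanged modulo $\ve^2$. By \eqref{rad}, $\cG^r$ contributes $-\ve e^2Qu^l\partial_k\mathsf A_l+O(\ve^2)$. Altogether
\[
\cB_k-\cB^s_k=\ve e^2Q\bigl(\partial_0\mathsf A_k+u^l\partial_l\mathsf A_k-u^l\partial_k\mathsf A_l\bigr)+O(\ve^2)
=-\ve e^2Q\sF^{rad}_{k\mu}u^\mu+O(\ve^2).
\]
Since $\cB^s$ has no term of order $\ve$, the lemma is proved. \myqed

\subsection{Approximate solutions}\label{approx}

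We reduce $\cB=0$ to a second order equation. Substitute $\frac d{d\tau}(M\gamma\dot q)=\sum\ve^n\mathsf f_n$, and its derivatives, into $\cB$. By lemma \ref{two}, the vanishing of the coefficient of $\ve^n$ determines $\mathsf f_n$ from $\mathsf f_0,\dots,\mathsf f_{n-1}$.

The force $\mathsf f_0$ is the Lorentz force. The force $\mathsf f_1$ is obtained by inserting $MU'=Q\sF U$ into \eqref{dirac}, which gives \eqref{LL}. The parity statements follow by induction from those for $\cB$. This proves parts (i) and (ii) of theorem \ref{all}.

Now let $q$ solve \eqref{odeN} with $q(0)=0$ and $\dot q(0)$ near $u_0$. For small $\ve$ it exists on $[0,T]$, with $p\in K$ and with all derivatives bounded uniformly. Let $w^N,j^N,\Omega^N$ be the formal solution for this curve, truncated after the power $\ve^N$. The corresponding truncation of $\lambda$ is $O(\ve^{N+1})$. Extend $u$ and $j^N$ as constants to $\tau\le0$, and define
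\[
W=(w^N,A,E),\qquad A=e\cG_\ve j^N,\qquad E=(\ve\partial_\tau-u\cdot\nabla)A,\qquad\Omega=\Omega^N .
\]

Along $\xi=q/\ve$, $\theta^\flat=\Omega$, the electromagnetic components of the residual are $0$ and $e\mathbb P(j^N-J_b(w^N,A))$. Lemma \ref{retarded}(i) therefore bounds the whole residual by
\begin{equation}\label{r0}
r_0(t)=C\bigl(\ve^{N+1}+\ve\langle t\rangle^{-3}\bigr).
\end{equation}
Lemma \ref{retarded}(ii) gives
\begin{equation}\label{W}
\|\partial_tW\|\le C\ve,\qquad\|W-S_p\|\le C(\ve+e\ve^{1/2}),\qquad\|W(0)-S_{p(0)}\|\le C\ve .
\end{equation}
The scalar part of $W-S_p$ is $O(\ve)$ in $\mathcal S$.

If $\sF=0$ for $\tau\le0$, then uniform motion with the undeformed soliton solves \eqref{sys} for $\tau\le0$. In that case the extension is smooth, the second term in \eqref{r0} is absent, and $W(0)=S_{p(0)}$.

\section{Radiation reaction: proof of theorems \ref{rr} and \ref{all}}

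\subsection{Proof of theorem \ref{all}}

Use $W$ and $\Omega$ from \S\ref{approx} as the reference family, with $p=(Q,\dot q(\ve t))$. Put $\sz=\ve\xi-q$. Moving the centre from $q/\ve$ to $\xi$ changes $b$ by $O((\ve\min(|\sz|,1)+\ve|\sigma|)\langle y\rangle)$. So (R3) holds with $r=r_0+C\ve\min(|\sz|,1)$. Conditions (R1) and (R2) follow from \eqref{ref} and \eqref{W}, once $e_0$ is small in terms of $K$ alone.

We have $|d\sz/dt|\le\ve|\sigma|$. Proposition \ref{growth} and Gronwall's inequality now give, on all of $[0,T/\ve]$,
\begin{equation}\label{lip}
\|v\|+|\sz|\le C\Bigl(\|v(0)\|+\int_0^{T/\ve}r_0\Bigr),\qquad|\dot\xi-u|\le C(\|v\|+r).
\end{equation}
In the situation of part (iii), $\|v(0)\|\le C\eta$ and $r_0=C\ve^{N+1}$. Together with \eqref{W}, this proves the theorem. \myqed

\begin{remark}\label{sharp}{\rm
Take $\ve=e$ and $\eta=0$ in theorem \ref{all}. Suppose that at some time the limiting trajectory is at rest, at a point where $\sF$ is a non-zero electric field $\mathbf E$. The first order term $w_1$ of the solution then satisfies
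\[
\J\cL w_1-i(\mathbf E\cdot y)w_p^0\in\mathfrak t_p .
\]
If the distance to the soliton family were $o(e)$, we would have $w_1\in\mathfrak t_p$, and hence $i(\mathbf E\cdot y)w_p^0\in\mathfrak t_p$.

On this last vector the expression $\omega\,\Im\varphi+\Re\varpi$ vanishes. On $\mathfrak t_p$ it equals $-\dot u\cdot\nabla f_\omega$, where $\dot u$ is the coefficient of $\partial_uw_p^0$. So $\dot u=0$, and then $\Im\varphi$ is a multiple of $f_\omega$. This forces $\mathbf E=0$, a contradiction. The bound $O(e)$ in theorem \ref{stab} therefore cannot be improved.}
\end{remark}

\subsection{Proof of theorem \ref{rr}}

Take $N=2$, so that $q$ solves \eqref{LL}. Put
\[
\eta_1=\eta+\ve,\qquad\kappa=\eta_1(\eta_1+\ve^{1/2}),\qquad t_1=\ve^{-1/2}.
\]
Estimate \eqref{lip} gives only $|\sz|\le C\eta_1$. We improve it by matching the momentum after the initial transient, and then using the conservation laws.

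Let $\Phi^*$ be $\cT W$ taken along $\xi=q/\ve$, $\theta^\flat=\Omega$. It solves \eqref{ham} up to an error $r_0$ in $\cH$. The laws \eqref{laws}, tested against bounded functions with bounded derivatives, thus hold for $\Phi^*$ up to $O(r_0)$. Write $\df G=G(\Psi)-G(\Phi^*)$ for a functional $G$.

\subsubsection{Choice of the initial velocity}

Let $\dot q(0)=u_*$, with $u_*$ near $u_0$. By \eqref{W} and \eqref{lip}, $\|v\|+|\sz|\le C(\eta_1+|u_*-u_0|)$. The forces on $\Psi$ and $\Phi^*$ differ by at most $C\ve(\|v\|+|\sz|)$, and $\int r_0\le C\ve$. Hence
\[
\df P(t_1)=M\bigl(\gamma(u_0)u_0-\gamma(u_*)u_*\bigr)+O\bigl(\eta_1+\ve^{1/2}|u_*-u_0|\bigr).
\]
The left side is continuous in $u_*$. For $C_2$ large it points inwards on the sphere $|u_*-u_0|=C_2\eta_1$. By Brouwer's theorem we may choose $u_*$ inside this sphere with $\df P(t_1)=0$.

With this choice, $\|v\|+|\sz|+|\dot\xi-u|\le C\eta_1$. This gives \eqref{close} and the bound for the scalar components. It also gives $|\sz|\le C\ve t_1\eta_1\le C\kappa$ on $[0,t_1]$. Note that $\int_{t_1}^{T/\ve}r_0\le C\ve^2$ and $\df Q=O(\ve^3)$.

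\subsubsection{Comparison of densities}

Let $\mathsf d$ be one of $J^\mu$, $T^{0\mu}$, and let $h(\tau,\mathsf x)$ have bounded derivatives up to order two. Write $\df{h\mathsf d}$ for the difference of the integrals $\int h(\ve t,\ve x)\mathsf d\,dx$. We claim that
\begin{equation}\label{dens}
\df{h\mathsf d}=h(\tau,q)\df{\mathsf d}+\sz\cdot\nabla h(\tau,q)\int\mathsf d(\Phi^*)+O(\kappa).
\end{equation}

We may assume that $h(\tau,q)=0$, so that $|h|\le C\min(1,\ve|y|+|\sz|)$ with $y=x-\xi$. Apart from $\V(\phi)$, the densities are quadratic in the fields $\phi$, $D_\mu\phi$, $F_{\mu\nu}$. The fields of $\Psi$ and $\Phi$ differ by $O(\eta_1)$ in $L^2$. By \eqref{W} and the $\langle y\rangle^{-2}$ decay of the soliton's field, the fields of $\Phi$ multiplied by $\min(1,\ve|y|)$ are $O(\ve^{1/2})$ in $L^2$. For the potential term we use
\[
|\V(\phi+\phi')-\V(\phi)|\le C(|\phi||\phi'|+|\phi'|^2+|\phi'|^6),\qquad\phi\text{ bounded}.
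\]
Replacing $\Psi$ by $\Phi$ therefore costs $O(\eta_1(\ve^{1/2}+|\sz|+\eta_1))=O(\kappa)$.

Next, $\mathsf d(\Phi)$ is the translate of $\mathsf d(\Phi^*)$ by $\sz/\ve$, up to $O(\ve|\sz|)$ in $L^1$. Taylor's formula for $h$ gives \eqref{dens}, with a further error $O(|\sz|^2+\ve^{1/2}|\sz|)=O(\kappa)$.

We also need the energy. Since $\Lambda'(S_p)=0$, \eqref{W} gives $\Lambda'(\Phi)=O(\ve^{1/2})$ in $\cH^*$. Moreover $\Lambda(\Phi)-\Lambda(\Phi^*)=O(\ve|\sz|)$. Hence $\df\Lambda=O(\kappa)$, that is,
\begin{equation}\label{en}
\df H=u\cdot\df P+O(\kappa).
\end{equation}

\subsubsection{Completion of the proof}

Let $h^l=(\mathsf x-q(\tau))^l\,\varsigma(\mathsf x-q(\tau))$. By \eqref{dens},
\[
\df{h^lJ^0}=Q\sz^l+O(\kappa),\qquad\df{h^lT^{00}}=H(\Phi^*)\sz^l+O(\kappa).
\]
Apply \eqref{laws} to $\Psi$ and to $\Phi^*$, and use \eqref{dens} again. Up to errors $O(\kappa+r_0/\ve)$, we obtain
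\begin{align*}
\frac d{d\tau}\df{h^lJ^0}&=\df{J^l},\\
\frac d{d\tau}\df{h^lT^{00}}&=\df{P^l}-u^l\df H+O(|\sz|),\\
\frac d{d\tau}\df{P^k}&=\sF^k{}_l(\tau,q)\df{J^l}+O(|\sz|).
\end{align*}
Substitute the first equation into the third and integrate by parts from $\tau_1=\ve t_1$. Integrate the second equation using \eqref{en}. The results are
\[
|\df P(\tau)|\le C\Bigl(\kappa+|\sz(\tau)|+\int_{\tau_1}^\tau|\sz|\Bigr),\qquad
|\sz(\tau)|\le C\Bigl(\kappa+\int_{\tau_1}^\tau\bigl(|\df P|+|\sz|\bigr)\Bigr).
\]
Gronwall's inequality gives $|\sz|\le C\kappa$, which is \eqref{track}. \myqed

\section{Proof of the main growth estimate}\label{pfgrowth}

We prove proposition \ref{growth}.

\subsection{Choice of position and phase}

Let $l_\alpha(t)=\int\langle v_\phi,\cT\chi_\alpha\rangle$, where $v_\phi$ is the first component of $v$. We choose $\xi,\theta$ so that the $l_\alpha$ are constant. By \eqref{ref},
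\[
\nabla_tv=\J\bigl(\Lambda'(\Psi)-\Lambda'(\Phi)\bigr)-R-\sigma^\alpha Z_\alpha\Phi .
\]
The first component of the first term is $O(\|v\|)$ in $L^2$. Also $\nabla_t\cT\chi_\alpha$ is affine in $\sigma$ and is $O(\ve+|\sigma|)$ in $L^2$. So $\dot l_\alpha=0$ is a linear system for $\sigma$, of the form
\[
\Bigl(\int\langle\chi_\alpha,\chi_{\alpha'}\rangle+O(c_0+\ve+\|v\|)\Bigr)\sigma^{\alpha'}=O(\|v\|+r).
\]
The $\chi_\alpha$ are independent, so the system has a solution with $|\sigma|\le C(\|v\|+r)$. This gives an ordinary differential equation for $(\xi,\theta,p)$ with continuous right side. By proposition \ref{lwp}, both $\Psi$ and these curves can be continued while $\|v\|\le c_1$ and $p\in K$.

\subsection{Coercivity}

For a functional $G$ write $G(\Psi|\Phi)=G(\Psi)-G(\Phi)-G'(\Phi)v$. With $C_*$ from lemma \ref{linear}, put
\[
\mathcal E=2\Lambda(\Psi|\Phi)+C_*\sum_\alpha\Bigl(\bigl(G_\alpha(\Psi)-G_\alpha(\Phi)\bigr)^2+l_\alpha^2\Bigr).
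\]
We claim that $\mathcal E$ is equivalent to $\|v\|^2$. The upper bound is clear.

By (R1), at the cost of $O(c_0+\|v\|)\|v\|^2$ we may replace $\mathcal E$ by its quadratic part at $\cT S^0_p$ with $e=0$. The electromagnetic part of this form decouples, and it is coercive because $|u|\le u_1<1$.

For the scalar part, pass to the frame \eqref{frame}. Choose a partition $\varsigma_1^2+\varsigma_2^2=1$ on the scale $\ve^{-1/2}$, with $\varsigma_1$ supported in $|y|\le2\ve^{-1/2}$ and $\varsigma_2$ in $|y|\ge\ve^{-1/2}$. The form is the sum of its values on $\varsigma_1v$ and $\varsigma_2v$, up to $o(1)\|v\|^2$ as $\ve\to0$. On the first support $|b|\le C\ve^{1/2}$, and lemma \ref{linear}(i) applies. On the second the soliton is negligible, and what remains is
\[
\int|\psi|^2+\sum_k|\cD_k\phi|^2+m^2|\phi|^2+2\langle\psi,u^k\cD_k\phi-i\Omega_p^0\phi\rangle .
\]
This is coercive for any external potential, because $|u|^2+(\Omega_p^0/m)^2<1$. The claim follows.

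\subsection{The energy identity}

Let $G$ be $H$, $\Pi_k$ or $Q$. The commutation rule $[\cD_\mu,\cD_\nu]=-\F_{\mu\nu}I$ shows that, along any regular path $\Psi(t)$,
\begin{equation}\label{cov}
\frac{dG}{dt}=G'\cD_0\Psi+\int\F_{0l}\frac{\delta G}{\delta a_l},\qquad
0=G'\cD_k\Psi+\int\F_{kl}\frac{\delta G}{\delta a_l},\qquad0=G'I\Psi .
\end{equation}
Here $\delta G/\delta a_l$ is $-J_l$, $-\delta_{kl}J_0$ or $0$ respectively. The integrals are therefore $O(\ve)$ in $C^2$ on bounded sets of $\cH$. Only the size of $\F$ enters, and not that of $a$.

Combining these identities with (R2), we get
\[
\frac d{dt}\Lambda(\Psi)=\Lambda'(\Psi)\nabla_t\Psi+\Gamma(\Psi)
\]
along every regular path, where $\Gamma$ is $O(\ve)$ in $C^2$. Apply this to $\Psi$, to $\Phi$, and to $\Phi+sv$, differentiating at $s=0$. Subtraction gives
\[
\frac d{dt}\Lambda(\Psi|\Phi)=\bigl(\Lambda'(\Psi)-\Lambda'(\Phi)\bigr)\nabla_t\Psi-\Lambda''(\Phi)(v,\nabla_t\Phi)+\Gamma(\Psi|\Phi).
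\]
Since $\J$ is skew, $\nabla_t\Psi=\J\Lambda'(\Psi)$ may be replaced by $Y=\J\Lambda'(\Phi)$ in the first term. Inserting \eqref{ref}, we find
\begin{multline}\label{id}
\frac d{dt}\Lambda(\Psi|\Phi)=\bigl(\Lambda'(\Psi)-\Lambda'(\Phi)-\Lambda''(\Phi)v\bigr)Y-\Lambda''(\Phi)(v,R)\\
-\sigma^\alpha\Lambda''(\Phi)(v,Z_\alpha\Phi)+\Gamma(\Psi|\Phi).
\end{multline}
Every term is continuous in $\Psi\in\cH$, so this holds for finite energy solutions.

The first and last terms of \eqref{id} are $O(\ve\|v\|^2)$, and the second is $O(\|v\|\|R\|)$. For the third, differentiate the last two identities of \eqref{cov} in the direction $v$:
\[
\Lambda''(\Phi)(v,Z_\alpha\Phi)=-\Lambda'(\Phi)Z_\alpha v+O(\ve\|v\|)=G_\alpha'(v)Y+O(\ve\|v\|)=O(\ve\|v\|).
\]
With (R3) and the bound for $\sigma$, the right side of \eqref{id} is thus $O(\ve\|v\|^2+r\|v\|)$.

Finally, $\cD_0\Phi=X(\Phi)+R+\sigma^\alpha Z_\alpha\Phi$, and $G_\alpha'(\Phi)Z_{\alpha'}\Phi=O(\ve)$ by \eqref{cov}. Comparing \eqref{laws} for $\Psi$ and $\Phi$ gives
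\[
\Bigl|\frac d{dt}\bigl(G_\alpha(\Psi)-G_\alpha(\Phi)\bigr)\Bigr|\le C(\ve\|v\|+r).
\]
Hence $\dot{\mathcal E}\le C(\ve\mathcal E+r\mathcal E^{1/2})$, and the proposition follows. \myqed

\appendix
\section{Appendices}

\subsection{Further properties of the solitons}\label{appsol}

Let $H^{s,n}=\langle y\rangle^{-n}H^s$, and put
\[
\mathcal X_s=H^{s+2,s}\times H^{s+1,s},\qquad\mathcal Y_s=H^{s+1,s}\times H^{s,s},\qquad s\ge4 .
\]

\begin{lemma}\label{linear}
Let $e=0$ and $p\in K$.

(i) There are $C_*,c>0$ such that
\[
\cL(w,w)+C_*\sum_\alpha\bigl((G_\alpha'(w_p^0)w)^2+\ell_\alpha(w)^2\bigr)\ge c\|w\|_{H^1\times L^2}^2 .
\]

(ii) The map $(w,\lambda)\mapsto(\J\cL w+\lambda\cdot\partial_pw_p^0,\ \ell(w))$ is an isomorphism from $\mathcal X_s\times\R^4$ to $\mathcal Y_s\times\R^4$ for every $s$, and depends smoothly on $p$.
\end{lemma}

\proof
Let $\mathfrak z$ be the span of the $Z_\alpha w^0_p$. Both $\cL$ and the $G_\alpha'$ vanish on $\mathfrak z$. The matrix $\partial_pG_\alpha(S_p^0)$ is invertible, because $G=(Q,-M_0\gamma u)$. So $\mathfrak t_p$ is symplectic, and the common kernel of the $G_\alpha'$ is $\mathfrak z\oplus\mathfrak n_p$. Since $\ell$ is injective on $\mathfrak z$, (POS) shows that $\cL$ is coercive on the common kernel of the eight functionals $G_\alpha'$, $\ell_\alpha$. This implies (i).

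For (ii), $\J\cL$ is a compact perturbation of an operator with constant coefficients. The symbol of that operator has determinant
\[
|\zeta|^2+m^2-(u\cdot\zeta-\Omega_p^0)^2\ge c\langle\zeta\rangle^2,
\]
so it is an isomorphism from $\mathcal X_s$ to $\mathcal Y_s$. The map in (ii) therefore has index zero.

Suppose that $(w,\lambda)$ lies in its kernel. Applying $G_\alpha'$ gives $\lambda=0$, so $\cL w=0$. Differentiating the soliton equation in $p$ gives
\[
\cL\,\partial_pw_p^0=(\partial_p\Omega_p^0)Q'-(\partial_pu^k)\Pi_k' .
\]
The map $p\mapsto(\Omega^0_p,u)$ is a local diffeomorphism, so pairing with $w$ gives $G_\alpha'w=0$. Then $w=0$ by (i). \myqed

\noindent{\em Proof of lemma \ref{charged}.}\quad
Consider \eqref{sys} at $\ve=0$, for $(w,j,\Omega,\lambda)\in\mathcal X_s\times H^{s,s}\times\R^5$. The operators $\cG_0$ and $(-\triangle)^{-1}$ gain two derivatives. Their kernels are homogeneous of degree $-1$ and smooth away from the origin. The system is thus a smooth equation on these spaces, with smooth dependence on $(p,e^2)$.

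At $e=0$ it is solved by the neutral soliton, and the linearization there is invertible. Indeed $j$ is determined by $w$, and for given $\Omega$ lemma \ref{linear}(ii) determines $(w,\lambda)$. The charge condition then determines $\Omega$. This is because $(\partial_Qw^0_p,\partial_Q\Omega_p^0)$ solves the other homogeneous equations, with $Q'\partial_Qw_p^0=1$ and $\partial_Q\Omega^0_p\ne0$.

The implicit function theorem with $s=4$ now gives a locally unique solution for $e\le e_0(K)$, with invertible linearization. By uniqueness it is fixed by $\mathcal P$. Inverting the constant coefficient part repeatedly shows that it is smooth. The remaining terms have coefficients which are $O(\langle y\rangle^{-1})$, so the same argument then raises the weight, and $w,j\in\mathcal S$.

For every $s$ the linearization is a compact perturbation of the one at $e=0$, and it is injective. So it is invertible for every $s$, with the same $e_0$. A second application of the implicit function theorem gives smooth dependence on $(p,e)$ in $\mathcal S$.

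Put $A_p=e\cG_0j$ and $E_p=-u\cdot\nabla A_p$; the stated bounds follow from the form of the kernel. We have $\J\Lambda'(S_p)=-(\lambda\cdot\partial_pw^0_p,0,0)$. By \eqref{cov}, $G_\alpha'\J\Lambda'=-\Lambda'Z_\alpha S_p=0$. Hence $\lambda=0$, and $S_p$ is a soliton.

Apply the two local laws in \eqref{laws} to this travelling wave. Multiply by $y\,\varsigma(y/n)$, integrate, and let $n\to\infty$. This gives $\int J^k=Qu^k$ and $P=Hu$. At fixed $Q$, the equation $\Lambda'(S_p)=0$ gives $dH=u\cdot dP$. So $H^2-|P|^2$ does not depend on $u$, and we call it $M^2$. Then $H=M\gamma$ and $P=M\gamma u$. \myqed

\subsection{Estimates for the retarded potential}

\begin{lemma}\label{retarded}
Let $u=\dot q$ and $j(\tau)\in\mathcal S$ be smooth on $[0,T]$, with $|u|\le u_1<1$, and extend them as constants to $\tau\le0$.

(i) There are coefficients $\cG_nj$, as described after \eqref{ret}, which grow polynomially in $y$ together with their derivatives. For every $N$ there is $N'$ such that
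\[
\Bigl|\cG_\ve j-\sum_{n\le N}\ve^n\cG_nj\Bigr|\le C\langle y\rangle^{N'}\bigl(\ve^{N+1}+\ve\langle t\rangle^{-3}\bigr),\qquad t=\tau/\ve,
\]
and likewise for derivatives in $y$. The second term is absent if the extension is smooth.

(ii) The pair $A=\cG_\ve j$, $E=(\ve\partial_\tau-u\cdot\nabla)A$ solves $(\ve\partial_\tau-u\cdot\nabla)E=\triangle A+\mathbb Pj$. In $\dot H^1\times L^2$ it is bounded with its spatial derivatives, and
\[
\|(A,E)-(\cG_0j,-u\cdot\nabla\cG_0j)\|\le C\ve^{1/2},\qquad\|\ve\partial_\tau(A,E)\|\le C\ve .
\]
The first difference vanishes at $\tau=0$.
\end{lemma}

\proof
(i) The kernel of $|\nabla|^{-1}\sin(s|\nabla|)$ is a uniform measure on the sphere of radius $|s|$, and its Newtonian potential is constant inside that sphere. So $\mathcal K_s(x)=0$ for $|x|<|s|$.

The integrand of \eqref{ret} is $\mathcal N(s,\ve s,y)$, where
\[
\mathcal N(s,h,y)=\bigl(\mathcal K_s*j(\tau-h)\bigr)(y+s\bar u),\qquad\bar u=\int_0^1u(\tau-s'h)\,ds' .
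\]
By the Fourier representation, $\mathcal K_s*j$ and its derivatives are bounded uniformly in $s$. If $|s|\ge C\langle y\rangle$, then $|y+s\bar u|\le\frac12(1+u_1)|s|$. In that case only the values of $j$ at distance at least $c|s|$ from the origin contribute. Hence, for every $n'$,
\[
|\partial_h^n\mathcal N|\le C\langle s\rangle^{-n'}\langle y\rangle^{n+n'},
\]
and likewise for derivatives in $y$. This holds for all $n$ when $0\le h\le\tau$, and for $n\le1$ when $h\ge0$.

Put
\[
\cG_nj=\frac1{n!}\int_0^\infty s^n\,\partial_h^n\mathcal N(s,0,y)\,ds .
\]
Use Taylor's formula in $h$ for $s\le t$, and the Lipschitz bound for $s>t$. This proves the estimate. If the extension is smooth, Taylor's formula applies for all $s$.

(ii) Insert a factor $\exp(-s's)$ in \eqref{ret}, take the Fourier transform, and let $s'\downarrow0$. With $\omega_\pm=\pm|\zeta|+\zeta\cdot u$, we obtain
\[
\hat A=\frac{\mathbb P(\mathcal I_+-\mathcal I_-)}{2i|\zeta|},\qquad\hat E=\frac{\mathbb P(\mathcal I_++\mathcal I_-)}2,\qquad
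\ve\partial_\tau\mathcal I_\pm=i\omega_\pm\mathcal I_\pm+\hat\jmath .
\]
At $\tau=0$, $\mathcal I_\pm$ equals $\mathcal I^0_\pm:=i\hat\jmath/\omega_\pm$. These formulas give the wave equation and the expression for $\cG_0$.

Now drop the signs. We have $|\omega|\ge(1-u_1)|\zeta|$, and the $\tau$ derivatives of $\omega$ are $O(|\zeta|)$. With $\mathcal I^1=\ve\partial_\tau\mathcal I^0/(i\omega)$,
\[
(\ve\partial_\tau-i\omega)(\mathcal I-\mathcal I^0)=-\ve\partial_\tau\mathcal I^0,\qquad
(\ve\partial_\tau-i\omega)(\mathcal I-\mathcal I^0-\mathcal I^1)=-\ve\partial_\tau\mathcal I^1 .
\]
Since $\omega$ is real, integration over $[0,T]$ gives, for every $n$,
\[
|\mathcal I-\mathcal I^0|\le C\min\bigl(|\zeta|^{-1},\ve|\zeta|^{-2}\bigr)\langle\zeta\rangle^{-n}.
\]
The right side has $L^2(\R^3)$ norm $O(\ve^{1/2})$. Also $\ve\partial_\tau\mathcal I=i\omega(\mathcal I-\mathcal I^0)$ is $O(\ve|\zeta|^{-1}\langle\zeta\rangle^{-n})$, which has norm $O(\ve)$. \myqed

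\end{document}
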